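\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\divi}{\operatorname{div}}

\begin{document}

\title{Irrational quotients by metacyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{The ground field is $\CC$ throughout.}

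\begin{abstract}
We find metacyclic subgroups $G\subset\mathrm{GL}_{p}(\CC)$ such that $\CC^{p}/G$ is not rational, and monomial automorphisms of prime order whose fields of invariants are not rational over $\CC$.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

Let $G$ be a finite subgroup of $\mathrm{GL}(V)$. The linear Noether problem asks whether $V/G$ is rational. This is true for abelian groups by \cite{Fi15}. The next case was treated in \cite{Hae71} and \cite{Haj83}.

\begin{theorem}
\label{theorem:Haeuslein}
Suppose that $G$ has an abelian normal subgroup of prime index $p$, and that the $p$-th cyclotomic field has class number one. Then $V/G$ is rational.
\end{theorem}

For arbitrary groups the answer is negative, because the unramified Brauer group of $V/G$ need not vanish \cite{Sa84a}, \cite{Bo87}. But it has remained an open problem whether the condition on the class number in Theorem~\ref{theorem:Haeuslein} can be dropped, even for the following groups.

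\begin{example}
\label{example:group}
Let $p\geqslant 5$ and $\ell\equiv 1\bmod p$ be primes, let $k$ be an integer of order $p$ modulo $\ell$, and let $\xi$ be a primitive $\ell$-th root of unity. Denote by $G_{p,\ell}\subset\mathrm{GL}_{p}(\CC)$ the group generated by
$$
\mathrm{diag}\Big(\xi,\xi^{k},\xi^{k^{2}},\ldots,\xi^{k^{p-1}}\Big)
$$
and the cyclic permutation of the coordinates. It is the non-abelian group of order $p\ell$. The quotient $\CC^{p}/G_{p,\ell}$ is retract rational by \cite{Sa82} and \cite{Sa84b}, so its unramified cohomology is trivial. It is rational if $\ell$ is the norm of an integer of the $p$-th cyclotomic field (cf.~\cite{KZ20}).
\end{example}

Our main result shows that most of these quotients are irrational.

\begin{theorem}
\label{theorem:main}
Let $p>10^{15}$ be a prime. Then $\CC^{p}/G_{p,\ell}$ is not rational for all $\ell$ in a set of density at least $1-2^{-p}$ among the primes congruent to $1$ modulo $p$.
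\end{theorem}

Let $p\geqslant 5$ be a prime, let $\zeta$ be a primitive $p$-th root of unity, and let $M\subset\ZZ[\zeta]$ be a non-zero ideal. Multiplication by $\zeta$ gives an automorphism $\gamma$ of the lattice $M$, of the dual lattice $N$, and of the torus $T=\mathrm{Spec}\,\CC[M]$. Put
$$
X_{M}=T\big/\langle\gamma\rangle,\qquad M^{+}=(1-\zeta)^{-1}M.
$$

\begin{definition}
\label{definition:width}
The width of the ideal $M$ is the number
$$
\mu(M)=\min\left\{\frac{1}{2p}\sum_{i=0}^{p-1}\big|\langle m,\gamma^{i}u\rangle\big|\ \ \text{such that}\ \ 0\ne m\in M^{+},\ 0\ne u\in N\right\}.
$$
\end{definition}

The width depends only on the class of $M$, and we will see that it is large for most classes when $p$ is large. We deduce Theorem~\ref{theorem:main} from the following statement.

\begin{theorem}
\label{theorem:product}
If $\mu(M)\geqslant 20$, then $X_{M}\times\PP^{1}$ is not rational.
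\end{theorem}

For the unirational variety $X_{M}$ itself, much more is true.

\begin{theorem}
\label{theorem:fibrations}
Suppose that $\mu(M)>2$. Let $X_{M}\dasharrow B$ be a dominant rational map such that $0<\dim B<\dim X_{M}$. Then every component of its general fiber is of general type.
\end{theorem}

In particular, the rationality problem for monomial automorphisms of finite order (see \cite{Haj81}) has a negative answer over $\CC$.

\begin{corollary}
\label{corollary:monomial}
For every prime $p>10^{15}$ there is a matrix of order $p$ in $\mathrm{GL}_{p-1}(\ZZ)$ whose monomial action on $\CC(x_{1},\ldots,x_{p-1})$ has a non-rational field of invariants.
\end{corollary}

We do not decide whether these quotients are stably rational, nor whether the quotient of the regular representation of $G_{p,\ell}$ is rational. Retract rational complex varieties that are not stably rational were recently announced in \cite{RR26}.

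Ideal classes were used by Swan \cite{Sw69} to obstruct rationality over $\QQ$, through the Galois group of the ground field. We use instead the Noether--Fano method \cite{IM71}, with ideas from its versions for conic bundles \cite{Sar80} and for direct products \cite{Pu05}. Equivariant rigidity of toric varieties was studied in \cite{CDK23} for groups that meet the torus in a large subgroup. The conclusion of Theorem~\ref{theorem:fibrations} was proved in \cite{AC08} for manifolds of Picard rank one with trivial canonical class.

\section{Two lemmas}
\label{section:lemmas}

Let $F$ be the function field of a variety. A divisorial valuation of $F$ is a valuation $v=c\cdot\ord_{E}$, where $c\in\QQ_{>0}$ and $E$ is a prime divisor on a smooth model of $F$. For a non-zero rational form $\eta$ of top degree, put
$$
A_{\eta}(v)=c\big(1+\ord_{E}(\eta)\big).
$$
This number does not change if we extend $v$ to a finite extension of $F$. It is non-negative if $\eta$ is a wedge product of forms $\dlog g$. The restriction of $v$ to a subfield containing $\CC$ is trivial or divisorial. For a finite-dimensional space of functions $\cL$, we denote by $v(\cL)$ the least value of $v$ on $\cL$.

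In this section $M$ is an arbitrary lattice of rank $n$, and $N$ is its dual. Let $K$ be the function field of the torus $T=\mathrm{Spec}\,\CC[M]$, and let $\omega$ be a non-zero translation invariant $n$-form on $T$. For a divisorial valuation $w$ of $K$, put $a(w)=A_{\omega}(w)$, and define $u(w)\in N_{\QQ}$ by
$$
w\big(x^{m}\big)=\big\langle m,u(w)\big\rangle.
$$
We use this formula also for fractional monomials $x^{\theta}$, where $\theta\in M_{\QQ}$. If $u(w)=0$, then $w$ has a center on $T$, and $a(w)$ is its log discrepancy.

For a polytope $P\subset M_{\RR}$, put $h_{P}(u)=-\min_{m\in P}\langle m,u\rangle$ and
$$
d_{M}(P)=\max\Big\{t\geqslant 0\ \text{such that}\ tm\in P-P\ \text{for some}\ 0\ne m\in M\Big\}.
$$
Every non-zero $u\in N_{\QQ}$ gives a toric valuation $w_{u}$. We have $a(w_{u})=0$, and $w_{u}(f)=-h_{P}(u)$ for a Laurent polynomial $f$ with Newton polytope $P$.

The first lemma is a toric analogue of continuous global generation on abelian varieties \cite{PP03}. Let $F$ be either $K$ or $K(y)$, let $Z$ be a smooth projective model of $F$, and let $\Xi$ be a nef and big $\QQ$-divisor on $Z$. Let $\mathcal{V}$ be the $K$-vector space of rational forms $\eta$ of top degree such that $A_{\eta}(v)+v(\Xi)>0$ for every divisorial valuation $v$ that is trivial on $K$.

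\begin{lemma}
\label{lemma:generation}
The space $\mathcal{V}$ is spanned by those forms $\eta$ for which there is $\theta\in M_{\QQ}$ such that
$$
A_{\eta}(v)+v(\Xi)+v\big(x^{\theta}\big)>0
$$
for every divisorial valuation $v$ of $F$.
\end{lemma}

\begin{proof}
Let $Y\supset T$ be a smooth projective toric variety, and let $H$ be a very ample divisor on $Y$. We may assume that $\pi\colon Z\to Y$ is a morphism and that $\Xi$ has simple normal crossing support. Choose an effective $\QQ$-divisor $E$ and a rational $\epsilon>0$ such that the pair $(Z,\lceil\Xi\rceil-\Xi+E)$ is klt and $\Xi-E-\epsilon\pi^{*}H$ is ample. Fix an integer $q\geqslant n/\epsilon$.

The $q$-th power map of $T$ extends to $Y$, and it pulls $H$ back to a divisor equivalent to $qH$. Let $K'\supset K$ be the corresponding field extension, and let $\pi'\colon Z'\to Y$ be a resolution of the base change of $\pi$. Denote by $\Xi'$ and $E'$ the pull-backs of $\Xi$ and $E$. We may assume that $Z'\to Z$ is \'etale over $T$ and that $\Xi'$ has simple normal crossing support.

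Let $\Phi$ be the fiber of $\pi'$ over a general point $z$. Let $\Gamma\sim_{\QQ}nH$ be $n$ times the average of many general members of $|H|$ through $z$. Put
$$
\Delta=\lceil\Xi'\rceil-\Xi'+E'+\pi'^{*}\Gamma.
$$
Near $\Phi$, the multiplier ideal of $\Delta$ is the ideal of $\Phi$. The divisor $\lceil\Xi'\rceil-\Delta$ is nef and big, since $q\epsilon\geqslant n$. By Nadel vanishing \cite[Theorem~9.4.8]{La04}, every section of $K_{Z'}+\lceil\Xi'\rceil$ on $\Phi$ extends to $Z'$. Hence the global sections of this divisor span $\mathcal{V}\otimes_{K}K'$.

These sections are exactly the forms $\eta'$ such that $A_{\eta'}(v)+v(\Xi')>0$ for all divisorial $v$. So they form a representation of the abelian group $\mathrm{Gal}(K'/K)$. It is spanned by eigenvectors, and an eigenvector equals $x^{\theta}\eta$ for some $\theta\in M_{\QQ}$ and $\eta\in\mathcal{V}$.
\end{proof}

The second lemma is an analogue of the bounds on singularities of theta divisors in \cite{EL97}.

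\begin{lemma}
\label{lemma:inequality}
Let $f\in\CC[M]$ be a non-zero Laurent polynomial with Newton polytope $P$, and let $w$ be a divisorial valuation of $K$. Put $u=u(w)$, and let $P^{u}$ be the face of $P$ on which $u$ is minimal. Then
$$
w(f)\leqslant -h_{P}(u)+d_{M}\big(P^{u}\big)a(w).
$$
\end{lemma}

\begin{proof}
Take a rational $t>0$ such that $td_{M}(P^{u})<1$.

Suppose first that $u=0$, so that $P^{u}=P$. Let $S$ be a rational polytope of dimension $n$ that is so small that $d_{M}(tP+S)<1$. It gives a nef and big toric $\QQ$-divisor $\Xi_{S}$. Applying Lemma~\ref{lemma:generation} to $F=K$ and $\Xi=\Xi_{S}-t\divi(f)$, we get $g\in K^{*}$ and $\theta\in M_{\QQ}$ such that
$$
a(v)+v\big(x^{\theta}g\big)+h_{S}\big(u(v)\big)>tv(f)
$$
for every divisorial $v$. The prime divisors on $T$ show that $g\in\CC[M]$. The toric valuations show that the Newton polytope of $x^{\theta}g$ lies in $tP+S$. Thus $g$ is a monomial. Taking $v=w$, we get $a(w)>tw(f)$, and the required inequality follows.

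Now suppose that $u\ne 0$. The ray spanned by $u$ gives a toric variety $T\cup O$, where $O$ is a torus that contains the center of $w$. Let $m$ be a vertex of $P^{u}$, and put $f'=x^{-m}f$. Then $f'$ is regular on $T\cup O$, and $f'|_{O}$ has Newton polytope $P^{u}-m$. By the previous case, the pair $(O,t\divi(f'|_{O}))$ is klt. By inversion of adjunction \cite[Theorem~5.50]{KM98}, the pair $(T\cup O,O+t\divi(f'))$ is log canonical near $O$. Hence $tw(f')\leqslant a(w)$, while $w(f')=w(f)+h_{P}(u)$.
\end{proof}

\section{Ideals}
\label{section:ideals}

From now on $M$ is a non-zero ideal in $\ZZ[\zeta]$, so that $n=p-1\geqslant 4$. Put $\mu=\mu(M)$ and $d(P)=d_{M^{+}}(P)$. Then $d(P)\geqslant d_{M}(P)$. Let $K_{0}\subset K$ be the function field of $X_{M}$.

Every $\gamma$-orbit in $M_{\RR}$ or $N_{\RR}$ has sum zero. In particular, a $\gamma$-invariant polytope contains the origin. The automorphism $\gamma$ has finitely many fixed points in $T$, and it preserves $\omega$.

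\begin{lemma}
\label{lemma:width}
Let $P$ be a $\gamma$-invariant polytope. Then $h_{P}(u)\geqslant\mu d(P)$ for every non-zero $u\in N$.
\end{lemma}

\begin{proof}
Suppose that $P$ contains $z$ and $z+tm$, where $t\geqslant 0$ and $0\ne m\in M^{+}$. Since $h_{P}(\gamma^{i}u)=h_{P}(u)$, we have
$$
h_{P}(u)+\big\langle z+tm,\gamma^{i}u\big\rangle\geqslant t\max\Big\{0,\big\langle m,\gamma^{i}u\big\rangle\Big\}.
$$
The sum of these inequalities is $ph_{P}(u)\geqslant\frac{t}{2}\sum_{i}|\langle m,\gamma^{i}u\rangle|$, and the right hand side is at least $tp\mu$.
\end{proof}

\begin{lemma}
\label{lemma:three-cases}
Let $w$ be a divisorial valuation of $K$ that takes integer values on $K_{0}^{*}$. Then
\begin{itemize}
\item either $u(w)$ is a non-zero vector in $N$,
\item or $u(w)=0$ and $a(w)\geqslant 2$,
\item or $w=\ord_{D}$ for a prime divisor $D\subset T$.
\end{itemize}
If $\gamma$ preserves $w$ and acts trivially on its residue field, then the second case holds.
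\end{lemma}

\begin{proof}
If the inertia group of $w$ is trivial, then $w$ takes integer values on $K^{*}$, and the assertion holds because $T$ is smooth.

Otherwise $u(w)=0$, the center of $w$ is a fixed point, and $w=\frac{c}{p}\ord_{E}$ for a positive integer $c$. There are local coordinates $z_{1},\ldots,z_{p-1}$ at this point such that $\gamma(z_{i})=\zeta^{i}z_{i}$. The positive integers $\ord_{E}(z_{i})$ are pairwise distinct, because $\gamma$ acts trivially on the residue field. Thus
$$
a(w)\geqslant\frac{1}{p}\sum_{i=1}^{p-1}\ord_{E}(z_{i})\geqslant\frac{p-1}{2}\geqslant 2.\qedhere
$$
\end{proof}

\begin{proposition}
\label{proposition:count}
Suppose that $p>10^{15}$. Then the proportion of ideal classes of width less than $20$ is smaller than $2^{-p}$.
\end{proposition}

\begin{proof}
The trace form identifies $N$ with $(1-\zeta)^{2-p}M^{-1}$. Suppose that $\mu<20$, and choose $m$ and $u$ that compute $\mu$. Put $\varphi_{i}=\langle m,\gamma^{i}u\rangle=\mathrm{Tr}(\zeta^{-i}mu)$. Then
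$$
\beta=pmu=\sum_{i=0}^{p-1}\varphi_{i}\zeta^{i}
$$
is a non-zero element of $\ZZ[\zeta]$. It is divisible by the integral ideal $m(M^{+})^{-1}$, whose class is inverse to the class of $M$.

The numbers $\varphi_{i}$ are congruent modulo $\ZZ$, and $\sum|\varphi_{i}|<40p$. Subtracting from all of them one number of absolute value at most $1/2$, we get $\beta=\sum k_{i}\zeta^{i}$, where $k_{i}\in\ZZ$ and $\sum|k_{i}|\leqslant 41p$. So there are at most
$$
2^{p}\binom{42p}{p}\leqslant(84e)^{p}
$$
possibilities for $\beta$. The norm of $\beta$ is at most $(41p)^{p-1}\leqslant p^{2p}$, and every non-zero prime ideal of $\ZZ[\zeta]$ has norm at least $p$. Hence $\beta$ has at most $2^{2p}$ ideal divisors. Therefore fewer than $1000^{p}$ classes have width less than $20$.

By \cite{MM76}, the class number of $\QQ(\zeta)$ is at least $(2\pi)^{-p/2}p^{(p-25)/4}$ for $p>200$. This exceeds $2000^{p}$ for $p>10^{15}$.
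\end{proof}

\begin{lemma}
\label{lemma:reduction}
In the notation of Example~\ref{example:group}, put $M=(\ell,\zeta-k)$. Then $\CC^{p}/G_{p,\ell}$ is birational to $X_{M}\times\PP^{1}$.
\end{lemma}

\begin{proof}
The Laurent monomials of degree zero that are invariant under the diagonal generator form the lattice
$$
\Big\{\big(m_{0},\ldots,m_{p-1}\big)\in\ZZ^{p}\ \text{such that}\ \sum m_{i}=0\ \text{and}\ \sum m_{i}k^{i}\equiv 0\bmod\ell\Big\}.
$$
The map $(m_{i})\mapsto\sum m_{i}\zeta^{i}$ identifies it with $(1-\zeta)M\cong M$, and it turns the cyclic permutation into $\gamma$. So the invariant rational functions of degree zero form the field $K_{0}$. The whole field of invariants is generated over $K_{0}$ by a homogeneous invariant of the least positive degree.
\end{proof}

Galois conjugate ideals have the same width, and prime ideals of degree one are equidistributed among the ideal classes. Thus Theorem~\ref{theorem:main} follows from Theorem~\ref{theorem:product}, Proposition~\ref{proposition:count} and Lemma~\ref{lemma:reduction}. Likewise, Corollary~\ref{corollary:monomial} follows from Theorem~\ref{theorem:fibrations} and Proposition~\ref{proposition:count}.

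\section{Fibrations}
\label{section:fibrations}

Here we prove Theorem~\ref{theorem:fibrations}. We may assume that $B$ is projective. Let $\overline{X}$ be a normal projective compactification of the affine variety $X_{M}$ whose boundary supports an effective ample divisor. Take a resolution $Z\to\overline{X}$ such that $Z\to B$ is a morphism. Let $E_{1},\ldots,E_{r}$ be the prime divisors on $Z$ that are not proper transforms of divisors on $X_{M}$, and let $w_{i}$ be an extension of $\ord_{E_{i}}$ to $K$.

Let $D\subset Z$ be the pull-back of a general very ample divisor on $B$. None of the divisors $E_{i}$ is a component of $D$. The corresponding divisor on $T$ is given by a Laurent polynomial. Let $f$ be the product of its $p$ conjugates, and let $P$ be the Newton polytope of $f$. Then $P$ is $\gamma$-invariant and $d(P)>0$. Put $t=1/(2d(P))$.

The quotient map $T\to X_{M}$ is \'etale in codimension one. Hence
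$$
K_{Z}+ptD\sim_{\QQ}\divi(\omega)-t\divi(f)+ptD=\sum_{i=1}^{r}\Big(a(w_{i})-tw_{i}(f)-1\Big)E_{i}.
$$
By Lemma~\ref{lemma:inequality}, the coefficient of $E_{i}$ is at least
$$
\frac{a(w_{i})}{2}+th_{P}\big(u(w_{i})\big)-1.
$$
If $u(w_{i})=0$, this is non-negative by Lemma~\ref{lemma:three-cases}. If $u(w_{i})\ne 0$, it is at least $\mu/2-1>0$ by Lemmas~\ref{lemma:width} and \ref{lemma:three-cases}. The latter case includes every divisor that lies over the boundary of $\overline{X}$.

Therefore $K_{Z}+ptD$ is big. So is its restriction to a component of a general fiber of $Z\to B$, and this restriction is the canonical class of the component. This proves Theorem~\ref{theorem:fibrations}.

\section{Rulings}
\label{section:rulings}

It remains to prove Theorem~\ref{theorem:product}. Suppose that $\mu\geqslant 20$ and that $X_{M}\times\PP^{1}$ is rational. Put $F_{0}=K_{0}(y_{0})$ and $F=K(y_{0})$, where $\gamma(y_{0})=y_{0}$. Identify $F_{0}$ with the function field of $\PP^{p}$, and let $\cL\subset F_{0}$ be the span of $1$ and the affine coordinates.

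We adjoin all fractional monomials to $F$, and we put $\gamma(x^{\theta})=x^{\gamma\theta}$. By a multiple of $\cL$ we mean a space $x^{\theta}g\cL$, where $\theta\in M_{\QQ}$ and $g\in F^{*}$. We call a divisorial valuation of $F$ admissible if it takes integer values on $F_{0}^{*}$. The Noether--Fano inequality takes the following form.

\begin{lemma}
\label{lemma:NF}
Let $\eta$ be a non-zero rational $p$-form on $T\times\PP^{1}$, let $g_{1},\ldots,g_{r}\in F^{*}$, and let $\beta_{1},\ldots,\beta_{r}$ and $t<p+1$ be real numbers. Then there is an admissible valuation $v$ such that
$$
A_{\eta}(v)+\sum_{i=1}^{r}\beta_{i}v(g_{i})-tv(\cL)<1.
$$
\end{lemma}

\begin{proof}
Adding one more function $g_{i}$, we may assume that $\eta$ is a form on $\PP^{p}$. Suppose that no such $v$ exists. For each prime divisor $E\subset\PP^{p}$, take the average of the opposite inequalities over the $\gamma$-orbit of an extension of $\ord_{E}$. We see that the divisor
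$$
\divi(\eta)+\sum_{i=1}^{r}\frac{\beta_{i}}{p}\divi\big(\mathrm{Nm}_{F/F_{0}}(g_{i})\big)+tH
$$
is effective, where $H$ is the hyperplane at infinity. But its degree is $t-p-1<0$.
\end{proof}

Since the numbers $\beta_{i}$ are arbitrary, Lemma~\ref{lemma:NF} also applies to multiples of $\cL$ and to forms $x^{\theta}\eta$.

Call an admissible valuation ramified if it takes a non-integer value on $F^{*}$.

\begin{lemma}
\label{lemma:ramified}
Let $v$ be ramified, and put $w=v|_{K}$. Then $w$ is non-trivial, $u(w)=0$, and
$$
A_{\omega\wedge\dlog g}(v)\geqslant a(w)\geqslant 2
$$
for every $g$ that lies in a finite extension of $F$ and is transcendental over $K$.
\end{lemma}

\begin{proof}
The automorphism $\gamma$ preserves $v$ and acts trivially on its residue field. Hence $w$ is non-trivial, and Lemma~\ref{lemma:three-cases} gives $u(w)=0$ and $a(w)\geqslant 2$. On a model where $w$ is given by a divisor, we can write $\omega=\phi\dlog z_{1}\wedge\cdots\wedge\dlog z_{n}$ with $w(\phi)=a(w)$. This gives the first inequality.
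\end{proof}

A ruling is a $\gamma$-equivariant embedding $\iota\colon K\to F$ over $\CC$ such that $F$ is generated over $\iota(K)$ by one element of $F_{0}$. Its degree is the degree of the base point free linear system that $\cL$ defines on the projective line over $\iota(K)$. This is a positive integer, because $\cL$ generates $F_{0}$.

We choose a ruling of the least possible degree $b$, and we identify $K$ with its image. Thus we still have $F=K(y_{0})$ with $y_{0}\in F_{0}$.

\section{Good coordinate}
\label{section:coordinate}

We keep the setting of Section~\ref{section:rulings}. This section is devoted to the following result.

\begin{proposition}
\label{proposition:coordinate}
There are $\theta\in M^{+}$, an element $y\in x^{\theta}F$, and a multiple $\cF$ of $\cL$ such that
\begin{itemize}
\item $F=K(x^{-\theta}y)$ and $\gamma(y)=\varepsilon y$, where $\varepsilon^{p}=1$,
\item $\cF\subset\CC[M^{+}][y]$, and $\gamma$ acts on $\cF$ by a scalar,
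\item the elements of $\cF$ have no common factor, and their largest degree in $y$ is $b$,
\item $d(R)<b/4$, where $R$ is the convex hull of the exponents of $x$ that occur in $\cF$.
\end{itemize}
\end{proposition}

Let $U$ be a $K$-vector space with a $\gamma$-invariant basis $z_{0},z_{1}$, where $z_{1}/z_{0}=y_{0}$. Clearing denominators in $\cL$, we get a $\CC$-vector space $\cG\subset\mathrm{Sym}^{b}U$ of $\gamma$-invariant binary forms without a common root such that $\cG/z_{0}^{b}$ is a multiple of $\cL$.

Let $w$ be a divisorial valuation of $K$. A frame over $w$ is a basis $e=(e_{0},e_{1})$ of $U\otimes K'$, where $K'$ is a finite extension of $K$ with a chosen extension of $w$. The frame is integral if this extension takes integer values. For a binary form $g$, let $w_{e}(g)$ be the least value of $w$ on the coefficients of $g$ in the basis $e$. The rule
$$
v_{e}\big(g/g'\big)=w_{e}(g)-w_{e}(g')
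$$
for forms of equal degree defines a divisorial valuation $v_{e}$ of $F$.

\begin{lemma}
\label{lemma:frames}
Every divisorial valuation $v$ of $F$ with $v|_{K}=w$ equals $v_{e}$ for some frame $e$. If $v(F^{*})=w(K^{*})=\ZZ$, then $e$ can be chosen integral.
\end{lemma}

\begin{proof}
The residue field of $v$ is transcendental over that of $w$. So an extension of $v$ to $\overline{K}(y_{0})$ is the Gauss valuation of a coordinate $(y_{0}-c)/r$, where $c,r\in\overline{K}$. This gives the first assertion. It also shows that the numbers $v(y_{0}-c)$ for $c\in\overline{K}$ are bounded from above.

For the second assertion, let $K^{sh}\subset\overline{K}$ be the strict henselization. Then $v$ takes integer values on $K^{sh}(y_{0})^{*}$. Choose $c\in K^{sh}$ such that $v(y_{0}-c)$ is maximal, and $r\in K$ with $w(r)=v(y_{0}-c)$. By maximality, the residue of $(y_{0}-c)/r$ does not lie in the residue field of $K^{sh}$, which is algebraically closed. Hence $v$ is the Gauss valuation of this coordinate.
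\end{proof}

Let $\det e$ be the determinant of $e$ with respect to $z_{0},z_{1}$. Put $\eta=\omega\wedge dy_{0}$. The function $A$ of the form $\omega\wedge d(e_{1}/e_{0})$ takes the value $a(w)$ at $v_{e}$. Thus
\begin{equation}
\label{equation:form}
A_{\eta}(v_{e})=a(w)-w(\det e)-2w_{e}(z_{0}).
\end{equation}
Consider the number
$$
\sigma(e)=w_{e}(\cG)+\frac{b}{2}\,w(\det e),
$$
which does not change when $e$ is multiplied by a scalar.

A basis of $\cG$ is a tuple of binary forms. It is semistable for $\mathrm{SL}_{2}$, because the forms have no common root. Fix an integer $r$ divisible by $2p$ such that the invariants of degree $r$ of such tuples cut out the null cone. For an invariant $I$ of degree $r$, let $I(\cG)$ be its value in a basis of determinant $1$. Its value in the basis $e$ is $I(\cG)(\det e)^{-rb/2}$. Therefore
\begin{equation}
\label{equation:GIT}
\sigma(e)\leqslant\frac{1}{r}\min_{I}w\big(I(\cG)\big)<\infty.
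\end{equation}
By semistable reduction (see \cite[Theorem~4.1]{Se72}, \cite[Lemma~5.3]{Mu77}), for every $w$ there is a frame in which a scalar multiple of the tuple is integral with semistable reduction. For this frame the first inequality in \eqref{equation:GIT} is an equality.

For each prime divisor $D\subset T$, choose a frame $e^{D}$ that maximizes $\sigma$ among the integral frames over $\ord_{D}$. For almost all $D$ we can take $(z_{0},z_{1})$. We choose one frame for each $\gamma$-orbit of divisors and transport it along the orbit. Then
$$
\sum_{D}(\ord_{D})_{e^{D}}(\cG)\,D\qquad\text{and}\qquad\sum_{D}\ord_{D}\big(\det e^{D}\big)\,D
$$
are $\gamma$-invariant divisors on $T$. If $\divi(g)$ is invariant, then $\gamma(g)/g$ is a monomial, so $x^{\theta}g$ is an eigenvector of $\gamma$ for some $\theta\in M^{+}$. Let $\nu$ and $\rho$ be such eigenvectors for these two divisors. Note that $\nu^{p},\rho^{p}\in K_{0}$.

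We now replace $\cG$ by $\cG/\nu$, the determinant by $\det/\rho$, and $\eta$ by $\rho\eta$. Then \eqref{equation:form} and \eqref{equation:GIT} still hold, and $I(\cG)\in K_{0}$. Moreover, for $w=\ord_{D}$ we have
\begin{equation}
\label{equation:normalization}
w_{e^{D}}(\cG)=w\big(\det e^{D}\big)=0,\qquad\sigma(e)\leqslant 0\ \text{for every integral frame}\ e.
\end{equation}
By \eqref{equation:GIT}, every $I(\cG)$ is now a $\gamma$-invariant Laurent polynomial. Put $J=I(\cG)$ for a general $I$, and let $rQ$ be the Newton polytope of $J$. For every non-zero $u\in N_{\QQ}$ there is a frame $e^{u}$ over $w=w_{u}$ such that
\begin{equation}
\label{equation:toric-frame}
w\big(\det e^{u}\big)=0,\qquad w_{e^{u}}(\cG)=-h_{Q}(u).
\end{equation}

\begin{lemma}
\label{lemma:small}
We have $d(Q)<b/40$.
\end{lemma}

\begin{proof}
Suppose that $d(Q)\geqslant b/40$. Put $\tau=\min\{2/b,1/(2d(Q))\}$. Then $\tau\mu d(Q)\geqslant 1$. For an admissible valuation $v$, put $w=v|_{K}$ and
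$$
\Theta(v)=A_{\eta}(v)-\frac{2}{b}\,v\big(\cG/z_{0}^{b}\big)+\Big(\frac{2}{b}-\tau\Big)\frac{v(J)}{r}.
$$
We show that $\Theta(v)\geqslant 1$, which contradicts Lemma~\ref{lemma:NF}.

If $w$ is trivial, then $v$ is not ramified, so $v$ is the order at a closed point of $\PP^{1}_{K}$ multiplied by a positive integer. The number $\Theta(v)$ equals this integer, since $\cG$ has no common root.

Otherwise $v=v_{e}$ for some frame, and \eqref{equation:form} gives
$$
\Theta(v)=a(w)-\frac{2}{b}\,\sigma(e)+\Big(\frac{2}{b}-\tau\Big)\frac{w(J)}{r}.
$$
If $w=\ord_{D}$, then $e$ can be chosen integral by Lemmas~\ref{lemma:ramified} and \ref{lemma:frames}. Then $\Theta(v)\geqslant 1$ by \eqref{equation:normalization}. In the two other cases of Lemma~\ref{lemma:three-cases}, we use \eqref{equation:GIT} and Lemmas~\ref{lemma:inequality} and \ref{lemma:width} to get
$$
\Theta(v)\geqslant a(w)-\tau\frac{w(J)}{r}\geqslant\frac{a(w)}{2}+\tau h_{Q}\big(u(w)\big)\geqslant 1.\qedhere
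$$
\end{proof}

On a suitable model of $F$ there is a $\QQ$-divisor $\Xi$ such that $v(\Xi)=v(\rho)-\frac{3}{b}v(\cG/z_{0}^{b})$ for all $v$. It is $\QQ$-linearly equivalent to $3/b$ times the pull-back of a hyperplane in $\PP^{p}$, so it is nef and big. For this divisor, the space $\mathcal{V}$ of Lemma~\ref{lemma:generation} consists of the forms $(c/z_{0})\,\omega\wedge dy_{0}$ with $c\in U$.

Let $\cS$ be the set of all $s=x^{\theta}c$, where $\theta\in M_{\QQ}$ and $0\ne c\in U$, that satisfy the inequalities of Lemma~\ref{lemma:generation}. Then $\cS$ is $\gamma$-invariant and contains two linearly independent elements. By \eqref{equation:form}, we have
$$
w_{e}(s)>\frac{3}{b}\,w_{e}(\cG)+w(\det e)-a(w)
$$
for every $s\in\cS$ and every frame $e$. Since $e^{D}$ is integral, this gives
\begin{equation}
\label{equation:sections}
w_{e^{D}}(s)\geqslant 0,\qquad w_{e^{u}}(s)\geqslant-\frac{3}{b}\,h_{Q}(u).
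\end{equation}

\begin{lemma}
\label{lemma:basis}
Let $s_{1},s_{2}\in\cS$ be linearly independent. Then $\det(s_{1},s_{2})\in\CC^{*}x^{m}$ for some $m\in\frac{6}{b}Q$. The coefficients of the forms of $\cG$ in the basis $s_{1},s_{2}$ lie in $\CC[M_{\QQ}]$, they have no common factor, and their exponents lie in $4Q-bm$.
\end{lemma}

\begin{proof}
By \eqref{equation:sections}, the determinant is a Laurent polynomial multiplied by a fractional monomial, and its exponents lie in $\frac{6}{b}Q$. It has only one exponent $m$, because $\frac{6}{b}d(Q)<1$ by Lemma~\ref{lemma:small}.

It follows that the matrix expressing $s_{1},s_{2}$ in the frame $e^{D}$ is invertible over the valuation ring. So the least order of the coefficients along $D$ is zero, by \eqref{equation:normalization}. The entries of the matrix expressing $e^{u}$ in the basis $s_{1},s_{2}$ have values at least $-\frac{3}{b}h_{Q}(u)-\langle m,u\rangle$. By \eqref{equation:toric-frame}, the value of $w_{u}$ on each coefficient is at least $-4h_{Q}(u)-b\langle m,u\rangle$.
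\end{proof}

Let $\Sigma\subset\PP^{1}(K)$ be the set of roots of the linear forms in $\cS$. It has at least two points.

Suppose that $\Sigma$ has exactly two points. Each of them is fixed by $\gamma$, since $p$ is odd. If $s\in\cS$, then $\gamma(s)/s$ is a ratio of two determinants, so it is a constant multiple of a fractional monomial by Lemma~\ref{lemma:basis}. Hence $s=x^{\theta}s'$ for some $\theta\in M_{\QQ}$ and some eigenvector $s'$ of $\gamma$. The set of all $\theta\in M_{\QQ}$ with $x^{\theta}s'\in\cS$ is convex and $\gamma$-invariant, so it contains zero. Thus $\cS$ contains two linearly independent eigenvectors $s_{1}$ and $s_{2}$. We put $y=s_{1}/s_{2}$ and $\cF=\cG/s_{2}^{b}$. By Lemma~\ref{lemma:basis}, we have $R-R\subset 4(Q-Q)$.

Suppose that $s_{1},s_{2},s_{3}\in\cS$ have distinct roots. Let $m_{ij}$ be the exponent of $\det(s_{i},s_{j})$. Then
$$
y=x^{m_{23}-m_{13}}s_{1}/s_{2}
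$$
lies in $F$, and its values at the three roots are $0$, $\infty$ and a non-zero constant. Put $\cF=\cG/s_{2}^{b}$. By Lemma~\ref{lemma:basis}, the polytope $R$ lies in a translate of $4Q+[0,b(m_{13}-m_{23})]$. Hence
$$
R-R\subset 10(Q-Q).
$$
If $\lambda$ is the cross-ratio of four distinct points of $\Sigma$, then $\lambda$ and $1-\lambda$ are both constant multiples of monomials, by Lemma~\ref{lemma:basis}. So $\lambda\in\CC$. Thus $y$ takes constant values at all points of $\Sigma$. Since $\gamma$ permutes these points, $\gamma(y)$ is obtained from $y$ by an element of $\mathrm{PGL}_{2}(\CC)$ of finite order. We diagonalize it by a linear change of $y$ with constant coefficients, which does not change $R$.

In both cases $\gamma(y)=\varepsilon y$, and $d(R)\leqslant 10d(Q)<b/4$. The elements of $\cF$ lie in $\CC[M_{\QQ}][y]$, they have no common factor, and their largest degree in $y$ is $b$. The ratio $\gamma(f)/f$ is the same for all non-zero $f\in\cF$, so it is a unit of this ring. After we multiply $\cF$ by a fractional monomial, this ratio becomes a constant.

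Finally, $y$ and the non-zero coefficients of the elements of $\cF$ are now eigenvectors of $\gamma$, and each of them lies in $x^{\theta}F$ for some $\theta\in M_{\QQ}$. For an eigenvector we must have $\gamma\theta-\theta\in M$, that is, $\theta\in M^{+}$. This completes the proof of Proposition~\ref{proposition:coordinate}.

\section{Translations}
\label{section:translations}

Take $\theta$, $y$, $\varepsilon$, $\cF$ and $R$ from Proposition~\ref{proposition:coordinate}. The polytope $R$ is $\gamma$-invariant and has its vertices in $M^{+}$. It is not a point, because $\cL$ generates $F_{0}$. So $d(R)\geqslant 1$. Put $t=1/(2d(R))$. Then
\begin{equation}
\label{equation:t}
t\leqslant 1/2,\qquad tb>2,\qquad th_{R}(u)\geqslant 10\ \text{for every non-zero}\ u\in N,
\end{equation}
where the last inequality is Lemma~\ref{lemma:width}.

Write $f\in\cF$ as $\sum f_{m}(y)x^{m}$. Since $\cF$ is a multiple of $\cL$, the class of $m+i\theta$ in $M^{+}/M\cong\ZZ/p$ is the same for all monomials $x^{m}y^{i}$ that occur in $\cF$. For $c\in\CC^{*}$ and $u\in N_{\QQ}$, put
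$$
k_{c}(u)=\min_{f\in\cF,\ m}\Big(\ord_{c}(f_{m})+\langle m,u\rangle\Big),\qquad\kappa_{c}=\sup_{u\in N_{\QQ}}k_{c}(u)\geqslant 0.
$$

\begin{lemma}
\label{lemma:kappa}
Only finitely many $\kappa_{c}$ are non-zero, $\sum\kappa_{c}\leqslant b$, and $\kappa_{\varepsilon c}=\kappa_{c}$. If $\varepsilon=1$ or $\theta\notin M$, then all $\kappa_{c}$ vanish.
\end{lemma}

\begin{proof}
Choose $f$ and $m$ with $f_{m}\ne 0$. Then $f_{\gamma^{i}m}\ne 0$ for all $i$, and
$$
k_{c}(u)\leqslant\frac{1}{p}\sum_{i=0}^{p-1}\ord_{c}\big(f_{\gamma^{i}m}\big).
$$
This gives the first two assertions. The third one holds because $\cF$ is $\gamma$-invariant.

Let $R_{c}$ be the set of exponents $m$ such that $f_{m}(c)\ne 0$ for some $f\in\cF$. It is not empty, and $\gamma(R_{\varepsilon c})=R_{c}$. If $\theta\notin M$, then each $f_{m}$ is a polynomial in $y^{p}$ multiplied by a power of $y$, so $R_{\varepsilon c}=R_{c}$. The same equality is obvious if $\varepsilon=1$. In these cases the convex hull of $R_{c}$ contains the origin, and so $k_{c}(u)\leqslant 0$ for all $u$.
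\end{proof}

The next lemma is where we use the minimality of $b$.

\begin{lemma}
\label{lemma:translation}
We have $k_{c}(u)\leqslant 0$ for all $c\in\CC^{*}$ and $u\in N$.
\end{lemma}

\begin{proof}
Suppose that $k=k_{c}(u)>0$. Then $\varepsilon\ne 1$ and $y\in F$ by Lemma~\ref{lemma:kappa}. Put $l_{i}=1-\varepsilon^{i}y/c$, so that $\gamma(l_{i})=l_{i+1}$. The formula
$$
\iota\big(x^{m}\big)=x^{m}\prod_{i=0}^{p-1}l_{i}^{-\langle m,\gamma^{i}u\rangle},\qquad m\in M,
$$
defines a $\gamma$-equivariant embedding $\iota\colon K\to F$ with $F=\iota(K)(y)$. It is a ruling, because the product of $y$ and a suitable eigenvector in $\iota(K)$ is invariant.

Fix an exponent $m_{0}$ that occurs in $\cF$. Every other such exponent $m$ lies in $m_{0}+M$, and the numbers $\langle m,\gamma^{i}u\rangle-k$ are integers. The elements
$$
\sum_{m}\iota\big(x^{m-m_{0}}\big)\,f_{m}(y)\prod_{i=0}^{p-1}l_{i}^{\langle m,\gamma^{i}u\rangle-k},\qquad f\in\cF,
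$$
form a multiple of $\cL$. They have no pole at $l_{0}=0$ by the definition of $k$, and no pole at $l_{i}=0$ by the $\gamma$-invariance of $\cF$. So they are polynomials in $y$ over $\iota(K)$ of degree at most $b-pk$. This contradicts the choice of $b$.
\end{proof}

Put $\beta_{c}=\max\{0,t\kappa_{c}-1/2\}$ and $\beta=tb-\sum\beta_{c}$. Then $\beta\geqslant 2$. Indeed, this follows from \eqref{equation:t} if all $\beta_{c}$ vanish. Otherwise Lemma~\ref{lemma:kappa} shows that at least $p$ of them are positive and that $\beta\geqslant p/2$.

For an admissible valuation $v$, put
$$
\Theta(v)=A_{\omega\wedge\dlog y}(v)+\frac{\beta}{2}\,v(y)+\sum_{c\in\CC^{*}}\beta_{c}\,v(y-c)-t\,v(\cF).
$$
This expression is of the kind considered in Lemma~\ref{lemma:NF}, because $y^{p}\in F$, and $y\in F$ unless all $\beta_{c}$ vanish. So we can fix an admissible $v$ with $\Theta(v)<1$.

Extend $v$ to the fraction field of $\CC[M^{+}][y]$, and define $u$ by $v(x^{m})=\langle m,u\rangle$. Then $u\in N$ by Lemma~\ref{lemma:three-cases}.

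\begin{lemma}
\label{lemma:horizontal}
The valuation $v$ is non-trivial on $\CC(y)$.
\end{lemma}

\begin{proof}
Suppose that it is trivial, and put $A=A_{\omega\wedge\dlog y}(v)$. We apply Lemma~\ref{lemma:inequality} to the lattice $M^{+}$ over the algebraic closure of $\CC(y)$, which is isomorphic to $\CC$. It gives
$$
\Theta(v)=A-tv(\cF)\geqslant A/2+th_{R}(u).
$$
Hence $u=0$ by \eqref{equation:t}, and $A<2$. By Lemma~\ref{lemma:ramified}, the valuation $v$ takes integer values on $F^{*}$. It has a center on the torus with coordinates $x$ and $x^{-\theta}y$, and $A$ is its log discrepancy. So $v$ is the order along a prime divisor of this torus. Then $A=1$ and $v(\cF)=0$, because $\cF$ has no common factor. We get $\Theta(v)=1$, a contradiction.
\end{proof}

Thus $j=v(y-c)$ is non-zero for some $c\in\CC$. If $v(y)\ne 0$, we take $c=0$. Put
$$
A=A_{\omega\wedge\dlog(y-c)}(v)\geqslant 0.
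$$
We apply Lemma~\ref{lemma:inequality} to a general $f\in\cF$ on the torus with character lattice $M^{+}\oplus\ZZ$ and coordinates $x$ and $y-c$. A non-zero vector $(m,i)$ orthogonal to $(u,j)$ has $m\ne 0$. So the coefficient of $A$ in that lemma is at most $d(R)$, and
\begin{equation}
\label{equation:vertical}
t\,v(\cF)\leqslant t\min\Big(\langle m,u\rangle+ij\Big)+A/2,
\end{equation}
where the minimum is taken over the monomials $x^{m}(y-c)^{i}$ that occur in $\cF$.

\begin{lemma}
\label{lemma:vertical}
We have $c=0$.
\end{lemma}

\begin{proof}
Suppose that $c\ne 0$. Then $v(y)=0$ and $j>0$, so that $A_{\omega\wedge\dlog y}(v)=A+j$. By \eqref{equation:vertical},
$$
\Theta(v)\geqslant A/2+j\Big(1+\beta_{c}-tk_{c}(u/j)\Big)\geqslant A/2+j/2.
$$
Hence $A<2$ and $j<2$. Then $v$ is not ramified, so $j=v(y^{p}-c^{p})$ is an integer. Thus $j=1$. Now the first inequality and Lemma~\ref{lemma:translation} give $\Theta(v)\geqslant 1$, a contradiction.
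\end{proof}

So $j=v(y)\ne 0$. For a general $f\in\cF$, the coefficients of $y^{0}$ and $y^{b}$ are non-zero and have $\gamma$-invariant Newton polytopes. Also, some monomial of $f$ has $\langle m,u\rangle=-h_{R}(u)$. Therefore the minimum in \eqref{equation:vertical} is at most
$$
\min\{0,bj\}-\max\big\{0,h_{R}(u)-b|j|\big\}.
$$
For either sign of $j$, we obtain
$$
\Theta(v)\geqslant\frac{A}{2}+\frac{\beta|j|}{2}+t\max\big\{0,h_{R}(u)-b|j|\big\}.
$$
Hence $A<2$ and $0<|j|<1$. So $v$ is not ramified, and $j-\langle\theta,u\rangle=v(x^{-\theta}y)$ is an integer. It follows that $u\ne 0$ and $\theta\notin M$. Then $\beta=tb$ by Lemma~\ref{lemma:kappa}, and \eqref{equation:t} gives
$$
\Theta(v)\geqslant t\max\Big\{\frac{b|j|}{2},\ h_{R}(u)-\frac{b|j|}{2}\Big\}\geqslant\frac{th_{R}(u)}{2}>1.
$$
This contradiction proves Theorem~\ref{theorem:product}, and with it Theorem~\ref{theorem:main}.

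\end{document}
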